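# On the Localization Length of Two-Dimensional Anderson Models with Dirac Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson model $H_0+\lambda V$ with i.i.d. site potentials on the honeycomb lattice, and on other two-dimensional lattices with symmetry protected Dirac points. For small $\lambda$ we prove that the localization length is at least $\exp(c/\lambda^2)$, the order predicted in physics. The bound concerns the asymptotic decay rate and allows arbitrary prefactors. It holds for the dynamics and, near the Dirac energy, for the Green function and almost surely for every eigenfunction.

## 1 Introduction

This paper concerns the operators
$$H_\lambda=H_0+\lambda V_\omega,\qquad \lambda>0,$$
on $\ell^2(\mathbb L)=\ell^2(\mathbb Z^2;\mathbb C^n)$, where $\mathbb L=\mathbb Z^2\times\{1,\dots,n\}$. Points $x,y\in\mathbb Z^2$ are called cells, and points $\alpha,\beta,\gamma\in\mathbb L$ are called sites. We write $|x|$ for the maximum norm; $|\alpha|$ and $|\alpha-\beta|$ refer to the cells of the sites. Throughout we assume the following.

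1. $H_0\psi(x)=\sum_{|e|\le1}t_e\psi(x+e)$ with real matrices $t_e=t_{-e}^*$. The graph on $\mathbb L$ formed by the nonzero hopping amplitudes is connected.
2. The symbol $h(k)=\sum_e t_ee^{ik\cdot e}$ satisfies $|h(k)^{-1}|\le C/|k|$ on $[-\pi,\pi]^2\setminus\{0\}$, and $K=\ker h(0)\ne\{0\}$.
3. A *symmetry* is a signed permutation of the sites that commutes with $H_0$ and normalizes the translation group $\mathbb Z^2$. Symmetries preserve the space of constant functions, so they induce a finite group of orthogonal maps of $K$. We assume that every real symmetric map of $K$ commuting with this group is a scalar.
4. $V_\omega$ is multiplication by i.i.d. variables $\omega_\alpha$. Their law has a bounded density $\rho$ and satisfies a logarithmic Sobolev inequality.

The last assumption covers Gaussian and uniform laws, and every density that is supported on a compact interval and bounded above and away from zero there. The first three hold in the following examples.

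*Honeycomb lattice.* Let $H_0$ be the adjacency matrix, and take as cells the hexagons of one class in the three-colouring of the faces. Then $n=6$ and both Dirac points are folded onto $k=0$. The space $K=K_A\oplus K_B$ consists of the vectors whose entries sum to zero on each sublattice. A primitive translation rotates both planes by $\pm2\pi/3$. The rotation about an $A$-site fixes $K_A$ and rotates $K_B$, and a reflection exchanges the planes. This gives Assumption 3.

*Kagome lattice.* Let $H_0$ be the adjacency matrix minus one. This is the line graph of the honeycomb lattice, and the incidence matrix carries the Dirac cones and the symmetries over.

*Square lattice with flux $\pi$.* Let $H_0\psi(x)=\sum_\pm[\psi(x\pm e_1)+(-1)^{x_1}\psi(x\pm e_2)]$, with cells of size $4\times4$. Then $H_0^2$ has symbol $4\cos^2p_1+4\cos^2p_2$, and $K=\{\psi:\psi(x+2e_\mu)=-\psi(x)\}$. The coordinate reflections separate the four classes of sites modulo $2$, and the magnetic translations permute them transitively.

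**Definition 1.1.** The *localization length* $\xi(\lambda)\in[0,\infty]$ is the infimum of all $\xi$ for which there is $A<\infty$ with
$$\mathbf E\sup_t|\langle\delta_\alpha,e^{-itH_\lambda}\delta_\beta\rangle|\le Ae^{-|\alpha-\beta|/\xi}\quad\text{for all }\alpha,\beta.$$
The *density of states measure* is $N_\lambda(B)=n^{-1}\sum_{|\alpha|=0}\mathbf E\langle\delta_\alpha,1_B(H_\lambda)\delta_\alpha\rangle$. The *Green function* is $G(\alpha,\beta;z)=\langle\delta_\alpha,(H_\lambda-z)^{-1}\delta_\beta\rangle$.

Scaling theory [AALR] predicts that localization lengths in two dimensions are exponential in $\lambda^{-2}$. The same order is predicted at a Dirac point [Fr, AE]. We ask whether one can prove
$$\xi(\lambda)\ge e^{c/\lambda^2}.\tag{1.1}$$

To our knowledge, (1.1) has not been established for any two-dimensional Anderson model. Schlag, Shubin and Wolff [SSW] showed that most states on $\mathbb Z^2$ extend over a length $\lambda^{-2+\eta}$. The later bounds [Ch, BDH] are also polynomial in $1/\lambda$. For two-dimensional band matrices, whose width $W$ plays the role of $1/\lambda$, Lai and Yang [LY] recently reached $\exp(W^{1-\eta})$, where $\exp(cW^2)$ is expected. Pure point spectrum on $\mathbb Z^2$ at every disorder has been announced in [O].

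We prove (1.1) under Assumptions 1–4, by an argument that partly resembles the method of Fischer and Hasler [FH], which builds on [CHK]. They separate the free states near a given energy, expand the rest in powers of $V$ and the reduced free resolvent, and combine the result with Wegner's estimate. At a Dirac point the separated states form the fixed space $K$. We control the entire sum of a similar expansion on boxes of side $e^{c/\lambda^2}$. Averaging over single sites then carries the information to arbitrary distances, and its cost $1/\lambda$ enters only through a logarithm.

There are $\kappa,\lambda_0>0$ such that the following statements hold for $0<\lambda\le\lambda_0$, with some energy $E_\lambda=O(\lambda)$ and
$$\ell=2^{\lfloor\kappa/\lambda^2\rfloor},\qquad I_\lambda=[E_\lambda-\ell^{-11},E_\lambda+\ell^{-11}].$$
On the honeycomb lattice with even $\rho$ one can take $E_\lambda=0$.

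- For $\ell^{-11}\le\delta\le1$ we have $c\delta^2\le N_\lambda([E_\lambda-\delta,E_\lambda+\delta])\le C\delta^2$ (Theorem 3.1). In particular $I_\lambda$ contains spectrum. Eigenfunctions concentrated on few sites carry a negligible part of it (Corollary 3.2).

- Let $\operatorname{Im}z>0$ and $|z-E_\lambda|\le\ell^{-11}$. With high probability the Green function has decayed only polynomially at distance $\ell$ (Theorem 4.1).

- For the same $z$ and all sites,
$$\mathbf E\ln|G(\alpha,\beta;z)|\ge-C\lambda^{-10}-e^{-c/\lambda^2}|\alpha-\beta|.$$
This is the main result, Theorem 5.1. It implies (1.1). It also implies that almost surely no eigenfunction with eigenvalue in $I_\lambda$ decays at an exponential rate larger than $e^{-c/\lambda^2}$ (Corollary 5.2).

We do not determine the best $c$, and we prove no upper bound on $\xi(\lambda)$. The method uses that the mean free path at a Dirac point is itself exponentially long. It does not apply to energies with a Fermi curve, so (1.1) remains open for the square lattice without flux.

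The difficulty is that the disorder is marginal: all dyadic scales contribute equally. The perturbed zero modes are expected to be multifractal, as in [LFSG], and hence not uniformly close to the free ones. We show instead that they have small mean oscillation in a multiplicative sense.

Several tools come from elsewhere. Bounding a corrector through its sensitivity to the disorder is a method of stochastic homogenization [GO], and correctors for random Dirac-type operators appear in [Ba]. Proposition 2.2 adapts Strömberg's proof [Ja] of the commutator theorem of [CRW]. Approximate multiplicativity of Green functions is used on trees in [AW2]. The passage to eigenfunctions follows Simon and Wolff [SW].

Section 2 defines the summed expansion. The probabilistic bound on it is used in Sections 3–5 and proved in Section 6. Appendix A contains the single site averages, and Appendix B lists the harmonic analysis we use.

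For a finite set $Q$ of cells, $\langle g\rangle_Q$ is the average of $g$, $\langle g\rangle_{Q,p}=\langle|g|^p\rangle_Q^{1/p}$, and $\|g\|_Q$ is the $\ell^2(Q)$ norm. Constants $c,C$ depend only on $H_0$ and $\rho$.

## 2 Finite Volume Approximation

Let $L\ge4$ be a power of two and $T=(\mathbb Z/L\mathbb Z)^2$. A *square* of side $r\le L$ is a set $Q=x+\{0,\dots,r-1\}^2$. We write $3^jQ$ for the concentric square of side $3^jr$, or for $T$ if $3^jr>L$. In this section $H=H_0+v$ acts on $T$, with a real potential $v$.

Let $P$ be the orthogonal projection of $\mathbb C^n$ onto $K$. The kernel of $H_0$ on $T$ consists of the constants in $K$, and $\Pi\psi=\langle P\psi\rangle_T$ projects onto it. With $G_1=H_0^{-1}\Pi^\perp$, the expansion of [FH] resembles the series $\sum_k(-G_1v)^k\Pi$. We define its sum by the equation it solves. If $\Pi^\perp H\Pi^\perp$ is invertible on the range of $\Pi^\perp$, there are unique $\Phi:T\to\operatorname{Hom}(K,\mathbb C^n)$ and $m\in\operatorname{End}(K)$ with
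$$H\Phi=m,\qquad\langle P\Phi\rangle_T=1.\tag{2.1}$$
The Schur complement $m=\Pi H\Pi-\Pi H\Pi^\perp(\Pi^\perp H\Pi^\perp)^{-1}\Pi^\perp H\Pi$ is real symmetric. Put $\phi=P\Phi$ and $\phi_Q=\langle\phi\rangle_Q$. The inclusion $K\subset\mathbb C^n$ is also denoted by $1$.

For invertible $A,B\in\operatorname{End}(K)$ let
$$\operatorname{dist}(A,B)=\ln\big(1+\max\{|AB^{-1}-1|,|BA^{-1}-1|\}\big).$$
This is a metric, since $1+|AB-1|\le(1+|A-1|)(1+|B-1|)$. Let $\operatorname{osc}_Q$ be the average of $\operatorname{dist}(\phi(x),\phi(y))$ over $x,y\in Q$, and define
$$X(v)=\max\Big\{\max_Q\operatorname{osc}_Q,\ \max_x|P^\perp\Phi(x)\phi(x)^{-1}|,\ L|m|,\ \|v\|_\infty\Big\}.$$
We set $X=\infty$ if $\Phi$ is undefined or some $\phi(x)$ is singular.

We assume $X\le\varepsilon$ until the end of Lemma 2.3. Here $\varepsilon\le1/(2\sqrt n)$ is a fixed small number depending only on $H_0$. The constants in these statements and in Lemma 6.1 do not depend on $\varepsilon$, and we choose $\varepsilon$ so small that their proofs apply.

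**Lemma 2.1.** *Every $\phi_Q$ is invertible. For squares $Q\subset Q'$ of sides $r,r'$ and all cells $x,y$,*
$$\langle\Phi\phi_Q^{-1}-1\rangle_{Q',100}+\langle\phi_Q\phi^{-1}-1\rangle_{Q',100}\le C\varepsilon(r'/r)^{1/100},\tag{2.2}$$
$$|\Phi(y)\phi(x)^{-1}-1|\le C\varepsilon(1+|x-y|)^{1/100},\qquad|\phi_Q^{-1}|\le CL^{1/100}.\tag{2.3}$$

*Proof.* Choose $y\in Q$ such that $g=\operatorname{dist}(\phi(\cdot),\phi(y))$ satisfies $\langle g\rangle_Q\le\varepsilon$. The mean oscillation of $g$ on every square is at most $\varepsilon$. By (B1), $\langle e^g-1\rangle_{Q,100}\le C\varepsilon$. Averaging gives $|\phi_Q\phi(y)^{-1}-1|\le C\varepsilon$. Hence $\phi_Q$ is invertible and
$$\langle e^{\operatorname{dist}(\phi,\phi_Q)}-1\rangle_{Q,100}\le C\varepsilon.$$
If $r'\le2r$, the triangle inequality averaged over $Q$ gives $\operatorname{dist}(\phi_Q,\phi_{Q'})\le C\varepsilon$. By iteration,
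$$\operatorname{dist}(\phi_Q,\phi_{Q'})\le C\varepsilon(1+\ln(r'/r)).$$
These two displays and $|\Phi\phi^{-1}-1|\le\varepsilon$ give (2.2). For (2.3), compare $\{x\}$ and $\{y\}$ with a smallest square containing both, and compare $Q$ with $T$, where $\phi_T=1$. ∎

We decompose a function $\psi$ on $T$ as
$$\psi=\Phi u+w,\qquad u=\phi^{-1}P\psi,\qquad Pw=0.$$
Put $f=\phi\nabla u$ and $D\psi=(f,w)$, where $\nabla_\mu u(x)=u(x+e_\mu)-u(x)$. Matrix valued functions are treated column by column.

Let $W=1$ or $W(x)=(1+|x-x_0|/r)^{-1}$ with $r\ge1$, and write $\|g\|_{p,W}^p=\sum|g|^pW$.

**Proposition 2.2.** *For $p\in\{3/2,2\}$ we have $\|D\psi\|_{p,W}\le C\|H\psi-mu\|_{p,W}$.*

*Proof.* All norms in this proof are $\|\cdot\|_{p,W}$. We first show that $f$ is nearly a gradient. Let $\mathcal R$ be the orthogonal projection onto gradients. For each square $Q$, the function $\phi_Q\phi^{-1}f=\nabla(\phi_Qu)$ is a gradient. Therefore
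$$(1-\mathcal R)f=(1-\mathcal R)g^Q,\qquad g^Q=(1-\phi_Q\phi^{-1})f.$$
By (2.2) and Hölder's inequality, $\langle g^Q\rangle_{3^jQ,5/4}\le C\varepsilon3^{j/100}\langle f\rangle_{3^jQ,4/3}$. We apply (B3) to $g^Q$ on $Q$, and use $Q=T$ to bound the mean value. In the notation of Appendix B this gives $((1-\mathcal R)f)^\#\le C\varepsilon Mf$. By (B2),
$$\|f-\mathcal Rf\|\le C\varepsilon\|f\|.\tag{2.4}$$

Next, (2.1) gives
$$(H\psi-mu)(x)=\sum_et_e\Phi(x+e)\big(u(x+e)-u(x)\big)+(H_0w+vw)(x).$$
Write each $u(x+e)-u(x)$ as a sum of at most two terms $\pm\phi(y)^{-1}f_\mu(y)$. By (2.3), $\Phi(x+e)\phi(y)^{-1}=1+O(\varepsilon)$. Thus
$$\|H\psi-mu-Bf-H_0w\|\le C\varepsilon\|D\psi\|,\tag{2.5}$$
where $B$ is the constant coefficient operator obtained by replacing these matrices by $1$. Since $h(0)K=0$, we have $B\nabla\psi_0=H_0\psi_0$ for every $K$-valued $\psi_0$.

Choose such a $\psi_0$ with $\nabla\psi_0=\mathcal Rf$. Let $h(0)^+$ be the inverse of $h(0)$ on $K^\perp$, extended by zero. By Assumption 2, the symbols
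$$(e^{ik_\mu}-1)Ph(k)^{-1},\qquad P^\perp h(k)^{-1}=h(0)^+\big(1-(h(k)-h(0))h(k)^{-1}\big)$$
satisfy the hypothesis of (B3). At $k=0$ we give them the values $0$ and $h(0)^+$. They map $H_0(\psi_0+w)$ to $\nabla_\mu\psi_0$ and to $w$, so
$$\|\mathcal Rf\|+\|w\|\le C\|B\mathcal Rf+H_0w\|.$$
With (2.4) and (2.5) we obtain $\|D\psi\|\le C\|H\psi-mu\|+C\varepsilon\|D\psi\|$. The last term can be absorbed. ∎

**Lemma 2.3.** *For a square $Q$ of side $r$,*
$$\langle\phi_Q(u-\langle u\rangle_Q)\rangle_{Q,5}\le Cr\langle D\psi\rangle_{Q,3/2},\tag{2.6}$$
$$\langle\psi-w\rangle_{Q,4}\le C|\langle\psi\rangle_Q|+C\|D\psi\|_Q.\tag{2.7}$$
*If $4\le r\le L^{1/2}$, then also*
$$r\|D\psi\|_Q\le C\big(\|\psi\|_{3Q}+r\|H\psi\|_{3Q}\big).\tag{2.8}$$

*Proof.* By (B4), the left side of (2.6) is at most
$$Cr\langle\phi_Q\phi^{-1}f\rangle_{Q,10/7}\le Cr\langle\phi_Q\phi^{-1}\rangle_{Q,30}\langle f\rangle_{Q,3/2},$$
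and (2.2) applies.

For (2.7), put $a=\phi_Q\langle u\rangle_Q$. Then $\psi-w-a=(\Phi\phi_Q^{-1}-1)a+\Phi(u-\langle u\rangle_Q)$. By (2.2) and (2.6),
$$\langle\psi-w-a\rangle_{Q,4}\le C\varepsilon|a|+C\|D\psi\|_Q.$$
Averaging over $Q$ shows that $|a|\le2|\langle\psi\rangle_Q|+C\|D\psi\|_Q$, and (2.7) follows.

For (2.8), choose a cutoff $\chi$ with $|\nabla\chi|\le C/r$, equal to $1$ within distance $1$ of $Q$ and to $0$ at distance at least $r$. Apply Proposition 2.2 to $\chi\psi$ with $p=2$ and $W=1$. We have $D(\chi\psi)=D\psi$ on $Q$ and $\|[H_0,\chi]\psi\|\le Cr^{-1}\|\psi\|_{3Q}$. Finally, $|m\phi(x)^{-1}|\le C/r$ by (2.3). ∎

The next proposition is proved in Section 6.

**Proposition 2.4.** *There is $\kappa_0>0$ such that, whenever $\lambda^2\ln L\le\kappa_0$, some $E$ with $|E|\le C\lambda$ satisfies*
$$\mathbf P\big(X(\lambda\omega-E)>\varepsilon\big)\le2e^{-c/\lambda^2}.$$

In Sections 3–5 we take $\ell=2^{\lfloor\kappa/\lambda^2\rfloor}$ and $L=\ell^{30}$. We choose $\kappa$ so small that Proposition 2.4 applies and, for small $\lambda$, its right side is at most $L^{-10}$. Let $E_\lambda$ be the resulting energy, and write $H=H_\lambda-E_\lambda$ for the operator on $\mathbb Z^2$. We always assume $\lambda\le\lambda_0$ with $\lambda_0$ small.

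Given a square $Q\subset\mathbb Z^2$ of side at most $L^{1/2}$, fix a square of side $L$ containing $5Q$ and identify it with $T$. Call $Q$ *good* if $X(\lambda\omega-E_\lambda)\le\varepsilon$ on this torus. This has probability at least $1-L^{-10}$. The operators on $T$ and on $\mathbb Z^2$ act identically near $3Q$. On a good square, Lemma 2.3 therefore applies to functions on $\mathbb Z^2$.

## 3 Density of States Estimates

As in [CHK, FH], we split the trace of a spectral projection into a free part and a remainder that can be moved to the left side.

**Theorem 3.1.** *For $\ell^{-11}\le\delta\le1$,*
$$c\delta^2\le N_\lambda([E_\lambda-\delta,E_\lambda+\delta])\le C\delta^2.$$

*Proof.* Let $I=[-\delta,\delta]$, and let $J\ge4$ be a large fixed integer. For the upper bound we may assume $\delta\le1/(2J)$. Choose a multiple $r$ of $J$ in $[1/(2\delta),1/\delta]$, and divide a square $Q$ of side $r$ into $J^2$ equal squares. Let $\Pi_Q$ project onto the functions supported in $Q$ that are constant on each of them. Its rank is $nJ^2$.

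If $Q$ is good, we apply (2.7) on the small squares and (2.8) on $Q$. This gives
$$\|\psi\|_Q^2\le C\|\Pi_Q\psi\|^2+CJ^{-2}\big(\|\psi\|_{3Q}^2+r^2\|H\psi\|_{3Q}^2\big).$$
Insert $\psi=1_I(H)\delta_\alpha$ and sum over $\alpha$. Since $r^2H^21_I(H)\le1_I(H)$,
$$\operatorname{tr}1_Q1_I(H)\le CJ^2+CJ^{-2}\operatorname{tr}1_{3Q}1_I(H).$$
If $Q$ is not good, the left side is at most $nr^2$. Taking expectations,
$$N_\lambda(E_\lambda+I)\le CJ^2r^{-2}+CJ^{-2}N_\lambda(E_\lambda+I)+L^{-10}.$$
For large $J$ this proves the upper bound.

For the lower bound, let $Q$ be good of side $r$, let $\chi$ be the cutoff from Lemma 2.3, and let $a\in K$ be a unit vector. The function $\psi=\chi\Phi\phi_Q^{-1}a$ has $\langle P\psi\rangle_Q=a$, so $\|\psi\|\ge r$. By (2.1)–(2.3), $\|H\psi\|\le C_0$ for a constant $C_0\ge2$. With $r=\lceil2C_0/\delta\rceil$ we get $\|1_I(H)\psi\|^2\ge\frac34\|\psi\|^2$. Hence $\operatorname{tr}1_{3Q}1_I(H)\ge3/4$, and taking expectations finishes the proof. ∎

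The next statement measures delocalization by the distribution of mass, in the spirit of [SSW].

**Corollary 3.2.** *Let $(\psi_j)$ be a measurable orthonormal family of eigenfunctions of $H_\lambda$ with eigenvalues in $I_\lambda$. For every site $\alpha$,*
$$\mathbf E\sum_j|\psi_j(\alpha)|^2\,1\{|\psi_j(\alpha)|^2>C\ell^{-11}\}\le\ell^{-100}N_\lambda(I_\lambda).$$

*Proof.* Take a square of side $r=\ell^{11}$ containing $\alpha$. If it is good, (2.7) and (2.8) give $|\psi_j(\alpha)|\le Cr^{-1/2}$ for all $j$. Otherwise the sum is at most $1$. The left side is thus at most $L^{-10}$, while $N_\lambda(I_\lambda)\ge c\ell^{-22}$. ∎

## 4 Finite Distance Estimates

Fix $z$ with $\operatorname{Im}z>0$ and $|z-E_\lambda|\le\ell^{-11}$, and put $\zeta=z-E_\lambda$. We omit $z$ from $G$, which is symmetric because $H$ is real. Fix an index $j_0$ with $|P\delta_{j_0}|\ge n^{-1/2}$, and call the sites $(x,j_0)$ *marked*.

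**Theorem 4.1.** *Let $\alpha$ be marked. With probability at least $1-\ell^{-5}$ both of the following hold.*

(a) *There is $\beta$ with $|\alpha-\beta|\in\{\ell,\ell+1\}$ and $|G(\alpha,\beta)|\ge\ell^{-2}$.*

(b) *The set $S_\alpha=\{\beta:|\alpha-\beta|\le2\ell,\ |G(\alpha,\beta)|\ge\ell^{-4}\}$ has at least $c\ell^2/(\ln\ell)^4$ elements.*

*Proof.* Let $x$ be the cell of $\alpha$ and $Q=\{y:|y-x|\le2\ell\}$. By (A.2), with the stated probability $Q$ is good and $|G(\alpha,\beta)|\le\ell^8$ for all sites $\beta$ in $Q$. We work on this event.

(a) Put $\Psi=\Phi\phi(x)^{-1}a$ with $a=P\delta_{j_0}/|P\delta_{j_0}|$. Then $|\Psi(\alpha)|\ge n^{-1/2}-\varepsilon\ge c$. By (2.1) and (2.3), on $Q$ we have
$$|\Psi|\le C\ell^{1/100},\qquad|(H-\zeta)\Psi|\le C\ell^{-11+1/100}.$$
With $A=\{y:|y-x|\le\ell\}$,
$$\Psi(\alpha)=\sum_\beta G(\alpha,\beta)\big(1_A(H-\zeta)\Psi+[H_0,1_A]\Psi\big)(\beta).$$
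The first term contributes at most $C\ell^{2+8-11+1/100}$, which tends to zero. The commutator is supported on the $O(\ell)$ sites with $|\alpha-\beta|\in\{\ell,\ell+1\}$. At one of them we must have $|G(\alpha,\beta)|\ge c\ell^{-1-1/100}\ge\ell^{-2}$.

(b) Put $\nu=20\ln\ell$ and
$$\chi(y)=\Big(\exp\big(-\nu\big||y-x|-\ell\big|/\ell\big)-e^{-\nu}\Big)_+,\qquad\psi=\chi\,G(\cdot,\alpha).$$
The function $\chi$ vanishes at $x$ and for $|y-x|\ge2\ell$. By (a), $\|\psi\|\ge\ell^{-2}/2$. For $|y-y'|\le1$ we have $|\chi(y)-\chi(y')|\le C\nu\ell^{-1}(\chi(y')+e^{-\nu})$. Since $(H-\zeta)\psi=[H_0,\chi]G(\cdot,\alpha)$, it follows that
$$\|H\psi\|\le|\zeta|\|\psi\|+C\nu\ell^{-1}\big(\|\psi\|+\ell^{-20}\ell^9\big)\le C\nu\ell^{-1}\|\psi\|.$$
Now (2.8) and (2.7) give
$$\|w\|_Q+\langle\psi-w\rangle_{Q,4}\le C\nu\ell^{-1}\|\psi\|.$$
The part of $\psi$ outside $S_\alpha$ has norm at most $C\ell^{-3}\le\|\psi\|/2$. Hölder's inequality on $S_\alpha$ therefore yields
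$$\tfrac12\|\psi\|\le C\nu\big(\ell^{-1}+(|S_\alpha|/\ell^2)^{1/4}\big)\|\psi\|.$$
This proves (b). ∎

## 5 Large Distance Estimates

Put $d(\alpha,\beta)=\max\{0,-\ln|G(\alpha,\beta;z)|\}$. By Lemma A.1, $d$ satisfies the triangle inequality up to a random error of order $\ln(1/\lambda)$. Theorem 4.1 says that $d$-balls of radius $4\ln\ell$ have large volume. Few such balls are therefore needed to join two sites at distance $\ell$.

**Theorem 5.1.** *For $\operatorname{Im}z>0$, $|z-E_\lambda|\le\ell^{-11}$ and all sites $\alpha,\beta$,*
$$\mathbf E\,d(\alpha,\beta)\le C(\ln\ell)^5\Big(1+\frac{|\alpha-\beta|}{\ell}\Big)\le C\lambda^{-10}+e^{-c/\lambda^2}|\alpha-\beta|.\tag{5.1}$$

*Proof.* First let $|\alpha-\beta|\le\ell$, and let $\mathcal B$ be the set of marked sites within distance $\ell$ of $\alpha$. Let $\mathcal E$ be the event that the conclusion of Theorem 4.1 holds for every site of $\mathcal B$, and that all sites within distance $3\ell$ of $\alpha$ satisfy
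$$d(\gamma,\gamma'')\le d(\gamma,\gamma')+d(\gamma',\gamma'')+C\ln\ell,\qquad d(\gamma,\gamma')\le C\ln\ell\ \text{ if }|\gamma-\gamma'|\le1.\tag{5.2}$$
Lemma A.1 with $t=10\ln\ell$ and a union bound give $\mathbf P(\mathcal E^c)\le C\ell^{-3}$.

Join $\gamma,\gamma'\in\mathcal B$ if $|\gamma-\gamma'|\le1$ or $S_\gamma\cap S_{\gamma'}\neq\emptyset$. This graph is connected. On $\mathcal E$, every joined pair satisfies $d(\gamma,\gamma')\le C\ln\ell$, by (5.2) and the symmetry of $d$.

Take a shortest path $\gamma_0,\dots,\gamma_k$ between the marked sites in the cells of $\alpha$ and $\beta$. The sets $S_{\gamma_0},S_{\gamma_2},S_{\gamma_4},\dots$ are disjoint, since otherwise the path could be shortened. They lie in a region with $O(\ell^2)$ sites, so Theorem 4.1(b) gives $k\le C(\ln\ell)^4$. Applying (5.2) along the path, we obtain $d(\alpha,\beta)\le C(\ln\ell)^5$ on $\mathcal E$.

Lemma A.1, applied along a chain of adjacent cells, gives $(\mathbf E\,d(\alpha,\beta)^2)^{1/2}\le C\ell\ln(1/\lambda)$. By the Cauchy–Schwarz inequality, $\mathcal E^c$ contributes at most $C\ell^{-1/2}\ln(1/\lambda)$ to the expectation. This proves (5.1) for $|\alpha-\beta|\le\ell$.

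Finally, Lemma A.1 implies
$$\mathbf E\,d(\alpha,\gamma)\le\mathbf E\,d(\alpha,\beta)+\mathbf E\,d(\beta,\gamma)+C\ln(1/\lambda).$$
Any two sites $\alpha,\beta$ can be joined by at most $1+|\alpha-\beta|/\ell$ steps of length at most $\ell$. This gives the general case. ∎

**Corollary 5.2.** *Let $c$ be the constant in (5.1).*

(a) *If $\mathbf E|G(\alpha,\beta;z)|^s\le Ae^{-s|\alpha-\beta|/\xi}$ for all $\alpha,\beta$, with some $s,A>0$ and some $z$ as in Theorem 5.1, then $\xi\ge e^{c/\lambda^2}$.*

(b) *The localization length satisfies $\xi(\lambda)\ge e^{c/\lambda^2}$.*

(c) *Almost surely, every eigenfunction $\psi$ of $H_\lambda$ with eigenvalue in $I_\lambda$ satisfies*
$$\limsup_{|\gamma|\to\infty}\frac{\ln|\psi(\gamma)|}{|\gamma|}\ge-e^{-c/\lambda^2}.\tag{5.3}$$

*Proof.* Jensen's inequality gives $\mathbf E|G|^s\ge e^{-s\mathbf Ed}$. Letting $|\alpha-\beta|\to\infty$ proves (a). Part (b) follows, because
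$$|G(\alpha,\beta;z)|\le(\operatorname{Im}z)^{-1}\sup_t|\langle\delta_\alpha,e^{-itH_\lambda}\delta_\beta\rangle|.$$

For (c), note that for almost every $E\in I_\lambda$ all boundary values $G(\alpha,\beta;E+i0)$ almost surely exist and are finite. Fix such an $E$. By Fatou's lemma, (5.1) and Lemma A.1 hold for these boundary values.

Apply (A.3) with $t=3\ln|\gamma|$ and the Borel–Cantelli lemma. It follows that $\liminf_{|\gamma|\to\infty}d(\alpha,\gamma)/|\gamma|$ almost surely does not depend on $\alpha$. This quantity is therefore translation invariant, and hence almost surely constant. By Fatou's lemma it is at most $e^{-c/\lambda^2}$. Thus $G(\cdot,\alpha;E+i0)$ almost surely satisfies (5.3).

Fix $\alpha$. Let $H'$ be obtained from $H_\lambda$ by replacing $\omega_\alpha$ with an independent copy $\omega'_\alpha$, and let $G'$ be its Green function. Let $B\subset I_\lambda$ be the set of energies that are eigenvalues of $H'$, or at which $G'(\cdot,\alpha;E+i0)$ does not exist or violates (5.3). By Fubini's theorem, $B$ is almost surely a null set. It does not depend on $\omega_\alpha$, so (A.1) gives $1_B(H_\lambda)\delta_\alpha=0$ almost surely.

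On this event, let $H_\lambda\psi=E\psi$ with $E\in I_\lambda$ and $\psi(\alpha)\ne0$. Then $E\notin B$. Since $E$ is not an eigenvalue of $H'$,
$$\psi=\lim_{\eta\downarrow0}(H'-E-i\eta)^{-1}(H'-E)\psi=\lambda(\omega_\alpha'-\omega_\alpha)\psi(\alpha)\,G'(\cdot,\alpha;E+i0).$$
Hence $\psi$ satisfies (5.3). Taking all sites $\alpha$ completes the proof. ∎

## 6 Bounding the Summed Expansion

It remains to prove Proposition 2.4. We return to $H=H_0+v$ on $T$. An *observable* is one of the following functions $Z$ of $v$:
$$\operatorname{osc}_Q,\qquad P^\perp\Phi(x)\phi(x)^{-1},\qquad Lm,\qquad v_\alpha,\qquad\phi_R\phi_Q^{-1}-1.$$
In the last one, $R$ is one of the four quarters of a square $Q$ of even side. There are at most $CL^3$ observables. A dot denotes the one-sided derivative in a direction $\dot v$.

**Lemma 6.1.** *Let $X(v)\le\varepsilon$. Every observable satisfies $|Z|\le C$ and $|\dot Z|\le C\|\dot v\|_2$. Moreover,*
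$$\dot m=\langle\Phi^*\dot v\Phi\rangle_T,\tag{6.1}$$
*and $\|(\Pi^\perp H\Pi^\perp)^{-1}\|$ is bounded by a number depending only on $L$ and $H_0$.*

*Proof.* The bound on $Z$ follows from the definition of $X$ and (2.2).

Suppose that $\Pi\psi=0$ and $H\psi=g+b$ with a constant $b\in K$. Pairing with $\Phi$ and using (2.1) gives $b=-\langle\Phi^*g\rangle_T$. Hence $|b|\le C\langle g\rangle_{T,3/2}$. Since $\langle\phi u\rangle_T=0$, we have $\langle u\rangle_T=-\langle\phi(u-\langle u\rangle_T)\rangle_T$. Thus (2.6) and Proposition 2.2 give
$$\langle u\rangle_{T,5}\le CL\langle D\psi\rangle_{T,3/2}\le CL\langle g\rangle_{T,3/2}+C\varepsilon\langle u\rangle_{T,5}.$$
After absorbing the last term,
$$|b|+L^{-1}\langle u\rangle_{T,5}+\langle D\psi\rangle_{T,3/2}\le C\langle g\rangle_{T,3/2}.\tag{6.2}$$
This bounds the inverse. Differentiating (2.1) gives $H\dot\Phi=-\dot v\Phi+\dot m$ and $\Pi\dot\Phi=0$. This proves (6.1), and $L|\dot m|\le C\|\dot v\|_2$ follows from (2.2).

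Now let $\|\dot v\|_2=1$, fix a square $Q$ of side $r$, and take
$$\psi=\dot\Phi\phi_Q^{-1},\qquad g=-\dot v\Phi\phi_Q^{-1},\qquad b=\dot m\phi_Q^{-1}.$$
For a square $Q'\supset Q$ of side $r'$, (2.2) yields
$$\langle g\rangle_{Q',3/2}\le\langle\dot v\rangle_{Q',2}\langle\Phi\phi_Q^{-1}\rangle_{Q',6}\le\frac C{r'}\Big(\frac{r'}r\Big)^{1/100}.$$
Using this for $Q'=T$ in (6.2), we find
$$|b|+\langle mu\rangle_{Q',3/2}\le\frac CL\Big(\frac L{r'}\Big)^{2/5}\Big(\frac Lr\Big)^{1/100}\le\frac C{r'}\Big(\frac{r'}r\Big)^{1/100}.$$
Apply Proposition 2.2 with $p=3/2$ and the weight of scale $r$ centred in $Q$. Summing over the squares $3^jQ$,
$$\sum_Q|D\psi|^{3/2}\le C\sum_{j\ge0}3^{-j}(3^jr)^2\big((3^jr)^{-1}3^{j/100}\big)^{3/2}\le Cr^{1/2}.$$
Hence $\langle D\psi\rangle_{Q,3/2}\le C/r$. By (2.6), $Y=\phi_Q(u-\langle u\rangle_Q)$ satisfies $\langle Y\rangle_{Q,5}\le C$.

Put $A=\phi\phi_Q^{-1}$. From $\dot\phi=\phi u\phi_Q$ we compute
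$$\big(\phi(x)\phi(y)^{-1}\big)^{\boldsymbol\cdot}=A(x)\big(Y(x)-Y(y)\big)A(y)^{-1},$$
$$\big(\phi_R\phi_Q^{-1}\big)^{\boldsymbol\cdot}=\langle AY\rangle_R-\langle A\rangle_R\langle AY\rangle_Q.$$
Hölder's inequality and (2.2) now bound the derivatives of $\operatorname{osc}_Q$ and $\phi_R\phi_Q^{-1}$. Finally, for $Q=\{x\}$ the derivative of $P^\perp\Phi(x)\phi(x)^{-1}$ is $w(x)$, which is bounded by $|D\psi(x)|\le C$. ∎

From now on constants may depend on the fixed number $\varepsilon$. Put
$$F=\min\{X,\varepsilon\},\qquad\theta=\min\{1,2-2F/\varepsilon\}.$$
The function $X$ is locally Lipschitz on the open set $\{X<\infty\}$. The set $\{X\le\varepsilon\}$ is closed, because on it $(\Pi^\perp H\Pi^\perp)^{-1}$ and all $\phi(x)^{-1}$ are bounded. Lemma 6.1 therefore shows that $F$ and all products $\theta Z$, extended by zero, are Lipschitz functions of $v\in\mathbb R^{nL^2}$. Their Lipschitz constants for the Euclidean norm do not depend on $L$.

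The logarithmic Sobolev inequality gives dimension free Gaussian concentration for Lipschitz functions [Le, Chapter 5]. Thus, for $v=\lambda\omega-E$, if $g$ is $F$ or a matrix entry of some $\theta Z$,
$$\mathbf P(|g-\mathbf Eg|\ge t)\le2e^{-ct^2/\lambda^2}.\tag{6.3}$$
It remains to control the means.

**Lemma 6.2.** *Let $\lambda$ be small and $v=\lambda\omega-E$. If $\mathbf EF\le\varepsilon/4$ and $\mathbf E[\theta\operatorname{tr}m]=0$, then*
$$|E|\le C\lambda,\qquad\mathbf EF\le C_1\lambda\sqrt{\ln L}.$$

*Proof.* Let $\Omega_0=\{X\le\varepsilon/2\}$. On this event $\theta=1$, and (6.3) gives $\mathbf P(\Omega_0^c)\le2e^{-c/\lambda^2}$. Both $\theta$ and $\Omega_0$ are translation invariant. We bound $\bar Z=\mathbf E[\theta Z]$ for each type of observable.

*The observable $Lm$.* Here $\bar Z$ is real symmetric and traceless. Let $U$ belong to the finite group in Assumption 3. A symmetry inducing $U$ acts on the torus. It gives a permutation $\omega\mapsto\omega^U$ of the variables with $m(\omega^U)=Um(\omega)U^{-1}$. With positive probability, both $Lm(\omega)$ and $Lm(\omega^U)$ lie within $C\lambda$ of $\bar Z$. Hence $|U\bar ZU^{-1}-\bar Z|\le C\lambda$. The group average of $U\bar ZU^{-1}$ is scalar and traceless, so it vanishes. Thus $|\bar Z|\le C\lambda$.

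*The observables $v_\alpha$.* Averaging (2.1) over $T$ gives
$$h(0)\langle\Phi\rangle_T+\langle v\Phi\rangle_T=m.\tag{6.4}$$
Applying $P$, we get $E=\lambda\langle PV_\omega\Phi\rangle_T-m$. The right side is $O(\lambda)$ with positive probability. Hence $|E|\le C\lambda$ and $\mathbf Ev_\alpha^2\le C\lambda^2$.

*The observables $Z_x=P^\perp\Phi(x)\phi(x)^{-1}$.* The mean $\bar Z$ does not depend on $x$. On $\Omega_0$, the normalization $\phi_T=1$ gives
$$\bar Z=\langle(\bar Z-Z_x)\phi(x)\rangle_{x\in T}+\langle P^\perp\Phi\rangle_T.$$
By (2.2) and (6.4), $|\bar Z|\le C\langle\bar Z-\theta Z_x\rangle_{T,2}+C\langle v\rangle_{T,2}$ on $\Omega_0$. Taking expectations over $\Omega_0$ and using (6.3), we obtain $|\bar Z|\le C\lambda$.

*The observables $Z_x=\phi_{R+x}\phi_{Q+x}^{-1}-1$.* Both $\phi_{R+x}$ and $\phi_{Q+x}$ average to $1$ over $x\in T$. Hence $\bar Z=\langle(\bar Z-Z_x)\phi_{Q+x}\rangle_{x\in T}$ on $\Omega_0$. As before, $|\bar Z|\le C\lambda$. By (6.3),
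$$\mathbf E|\theta Z_x|^4\le C\lambda^4.\tag{6.5}$$

*The observables $\operatorname{osc}_Q$.* Let $Q_j(x)$ be the dyadic square of side $2^j$ containing $x$. Then
$$\phi(x)-1=\sum_{0\le j<\log_2L}\big(\phi_{Q_j(x)}-\phi_{Q_{j+1}(x)}\big).$$
The summands are orthogonal in $\ell^2(T)$ for the Hilbert–Schmidt inner product. Each has the form $Z\phi_{Q_{j+1}(x)}$ with $Z$ as in (6.5). On $\Omega_0$ we have $\langle\phi\rangle_{T,4}\le C$. The Cauchy–Schwarz inequality and translation invariance thus give, for every $x$,
$$\mathbf E\,1_{\Omega_0}|\phi(x)-1|^2=\mathbf E\,1_{\Omega_0}\langle|\phi-1|^2\rangle_T\le C\lambda^2\ln L.$$
Similarly, (2.2) gives $\mathbf E\,1_{\Omega_0}|\phi(x)^{-1}|^2\le C$. Since $\operatorname{dist}(\phi,1)\le|\phi-1|(1+|\phi^{-1}|)$, it follows that
$$\mathbf E[\theta\operatorname{osc}_Q]\le C\lambda\sqrt{\ln L}+\varepsilon\mathbf P(\Omega_0^c)\le C\lambda\sqrt{\ln L}.$$

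Now $\theta X$ is the maximum of at most $CL^3$ variables $|\theta Z|$. All $\theta Z$ have means $O(\lambda\sqrt{\ln L})$ and satisfy (6.3). Hence $\mathbf E[\theta X]\le C\lambda\sqrt{\ln L}$. The lemma follows from $F\le\theta X+\varepsilon1_{\Omega_0^c}$. ∎

*Proof of Proposition 2.4.* Fix $L$ and put $\mathcal F(\lambda)=\inf_E\mathbf EF(\lambda\omega-E)$. This function is continuous because $F$ is Lipschitz, and $\mathcal F(0)=0$. Let $\varepsilon'>0$ be a small constant. We claim that if $\lambda>0$ is small, uniformly in $L$, and $\mathcal F(\lambda)<\varepsilon'$, then some $E$ satisfies the hypotheses of Lemma 6.2.

Choose $E_0$ with $\mathbf EF(\lambda\omega-E_0)<\varepsilon'$, and let $|E-E_0|\le3\varepsilon'/L$. Passing from $E_0$ to $E$ changes $F$ by at most $C\varepsilon'$. For small $\varepsilon'$ we therefore have $\mathbf EF\le\varepsilon/4$ on this whole interval.

The event $F(\lambda\omega-E_0)\le2\varepsilon'$ has probability at least $1/2$. On it, $X\le\varepsilon/2$ throughout the interval, and (6.1) gives
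$$\partial_Em=-\langle\Phi^*\Phi\rangle_T\le-\phi_T^*\phi_T=-1.$$
On this event we thus have $Lm\ge\varepsilon'$ at the left endpoint and $Lm\le-\varepsilon'$ at the right endpoint. By (6.3), for small $\lambda$ the continuous function $E\mapsto\mathbf E[\theta\operatorname{tr}m]$ changes sign. This proves the claim.

Choose $\kappa_0$ so small that $C_1\sqrt{\kappa_0}\le\varepsilon'/2$ and that the claim and Lemma 6.2 apply whenever $\lambda^2\ln L\le\kappa_0$. In this range, $\mathcal F(\lambda)<\varepsilon'$ implies $\mathcal F(\lambda)\le\varepsilon'/2$. By continuity, $\mathcal F<\varepsilon'$ in the entire range. The claim then provides $E$ with $\mathbf EF\le\varepsilon/4$, Lemma 6.2 gives $|E|\le C\lambda$, and (6.3) gives the probability bound. ∎

**Remark 6.3.** On the honeycomb lattice, conjugation by the sublattice sign shows that $X(-v)=X(v)$ and $\operatorname{tr}m(-v)=-\operatorname{tr}m(v)$. For even $\rho$ we thus have $\mathbf E[\theta\operatorname{tr}m]=0$ at $E=0$. The continuity argument then applies directly to $\mathbf EF(\lambda\omega)$, so one can take $E_\lambda=0$.

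## Appendix A: Single Site Averages

We use two standard consequences of the boundedness of $\rho$; see [We], [AM] and [AW1, Chapters 4, 5 and 8]. For a Borel set $B$ that does not depend on $\omega_\alpha$,
$$\int\langle\delta_\alpha,1_B(H_\lambda)\delta_\alpha\rangle\rho(\omega_\alpha)\,d\omega_\alpha\le\|\rho\|_\infty|B|/\lambda.\tag{A.1}$$
For the restriction of $H_\lambda$ to any set of sites and for $\operatorname{Im}z>0$,
$$\mathbf P(|G(\alpha,\beta;z)|>t)\le C/(\lambda t).\tag{A.2}$$

**Lemma A.1.** *Let $\lambda\le1/2$, $|z|\le1$, $\operatorname{Im}z>0$ and $t\ge0$. For given sites, each of the inequalities*
$$d(\alpha,\gamma)\le d(\alpha,\beta)+d(\beta,\gamma)+C(t+\ln(1/\lambda)),\tag{A.3}$$
$$d(\alpha,\beta)\le C(t+\ln(1/\lambda))\qquad\text{if }|\alpha-\beta|\le1,\tag{A.4}$$
*fails with probability at most $Ce^{-t}$.*

*Proof.* Let $G^\beta$ be the Green function with the site $\beta$ removed. We set it to zero if one of its arguments is $\beta$. The Schur complement formula gives
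$$G(\alpha,\beta)=\frac a\tau,\qquad G(\beta,\gamma)=\frac b\tau,\qquad G(\alpha,\gamma)=g+\frac{ab}\tau,\qquad\tau=\lambda\omega_\beta-\Sigma.$$
Here $g=G^\beta(\alpha,\gamma)$, $a$, $b$ and $\Sigma$ do not depend on $\omega_\beta$. Conditionally on the other variables, $\tau$ lies in a given disc of radius $r$ with probability at most $Cr/\lambda$. Apart from a bounded term, $\Sigma$ is a fixed linear combination of boundedly many entries of $G^\beta$. By (A.2), for $0<s\le1/4$ we thus have
$$s^{1/2}\le|\tau|\le s^{-1/4}$$
outside an event of probability $Cs^{1/4}/\lambda$. Assume these bounds.

If $|G(\alpha,\gamma)|<s|G(\alpha,\beta)G(\beta,\gamma)|$, then $|\tau||1+q\tau|<s$ with $q=g/(ab)$. Hence $|1+q\tau|<s^{1/2}$. This forces $|q|\ge s^{1/4}/2$, and so $|\tau+1/q|\le2s^{1/4}$. If $|G(\alpha,\gamma)|<s|g|$, then $|\tau+ab/g|\le s^{3/4}$. Consequently,
$$\mathbf P\Big(|G(\alpha,\gamma)|<s\max\{|G(\alpha,\beta)G(\beta,\gamma)|,|G^\beta(\alpha,\gamma)|\}\Big)\le Cs^{1/4}/\lambda.\tag{A.5}$$
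The choice $s=\lambda^4e^{-4t}$ proves (A.3).

Estimate (A.5) also holds for restrictions of $H_\lambda$. Suppose that $\alpha,\gamma$ are joined by a nonzero hopping amplitude, and remove their other neighbours one at a time. By (A.5), outside an event of probability $Ce^{-t}$, the original $|G(\alpha,\gamma)|$ is at least $s^C$ times the modulus of the Green function of the isolated pair. Inverting a $2\times2$ matrix shows that the latter is at least $c(1+|\omega_\alpha|)^{-1}(1+|\omega_\gamma|)^{-1}$. This proves (A.4) for such pairs. By Assumption 1 and periodicity, sites at distance at most $1$ are joined by paths of bounded length. The general case follows from (A.3). ∎

## Appendix B: Harmonic Analysis on the Torus

The following statements are the discrete periodic forms of classical results, with constants independent of $L$. For (B1)–(B3) see [Du, Chapters 5–8]. Put
$$Mg(x)=\sup_{Q\ni x}\langle g\rangle_{Q,4/3},\qquad g^\#(x)=|\langle g\rangle_T|+\sup_{Q\ni x}\langle g-\langle g\rangle_Q\rangle_{Q,1}.$$

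**(B1) John–Nirenberg inequality.** If $\langle g-\langle g\rangle_Q\rangle_{Q,1}\le\varepsilon$ for all squares, then $\langle\exp(c|g-\langle g\rangle_Q|/\varepsilon)\rangle_Q\le C$ for all squares.

**(B2) Fefferman–Stein and Muckenhoupt inequalities.** The weights $W$ of Section 2 have uniformly bounded $A_1$ constants. Hence, for $p\in\{3/2,2\}$,
$$\|g\|_{p,W}\le C\|g^\#\|_{p,W},\qquad\|Mg\|_{p,W}\le C\|g\|_{p,W}.$$

**(B3) Multipliers.** Let $\sigma$ be a bounded $2\pi$-periodic symbol whose derivatives of each order $j$ are $O(|k|^{-j})$ on $[-\pi,\pi]^2\setminus\{0\}$. The corresponding multiplier $S$ on $T$ is bounded on $\ell^{5/4}$. A dyadic decomposition of $\sigma$ shows that the gradient of its kernel is $O((1+|x|)^{-3})$. Splitting $g$ into its parts inside and outside $3Q$ gives
$$\langle Sg-\langle Sg\rangle_Q\rangle_{Q,1}\le C\sum_{j\ge0}3^{-j}\langle g\rangle_{3^jQ,5/4}.$$
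In particular $(Sg)^\#\le CMg$, so $S$ is bounded in the norms of (B2).

**(B4) Sobolev–Poincaré inequality.** On a square of side $r$,
$$\langle g-\langle g\rangle_Q\rangle_{Q,5}\le Cr\langle\nabla g\rangle_{Q,10/7}.$$
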